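\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\begin{document}
\title{A note on number fields with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
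From Vojta's height inequality for rational points, a proof of which has
recently been announced, we deduce that there are $O(N^\eps)$ number fields
of any fixed degree unramified outside $N$. The inequality therefore implies
the discriminant multiplicity conjecture, the $\ell$-torsion conjecture for
class groups and the upper bound in Malle's conjecture, as well as the
expected bounds for the number of exotic forms of weight one and of elliptic
curves of given conductor.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{duke2}, Duke proposed that the number of fields of degree $n$ and
absolute discriminant $D$ is $O_{n,\eps}(D^\eps)$. Ellenberg and Venkatesh
\cite{EV1} related this \emph{discriminant multiplicity conjecture} to
Malle's conjecture \cite{malle}. It also implies the \emph{$\ell$-torsion
conjecture} of Brumer--Silverman \cite{BS}, Duke and Zhang \cite{zhang},
according to which the $\ell$-torsion in the class group of such a field has
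size $O_{n,\ell,\eps}(D^\eps)$; see \cite{PTW}. In this note we derive both
conjectures, for all $n$ and $\ell$, from Vojta's height inequality.

Duke's conjecture is known for nilpotent Galois groups \cite{KW}. Already for
cubic fields, however, the best exponent is only a little below $\frac13$
\cite{EV2,CK}, and for large $n$ it is $O((\log n)^2)$ \cite{LOT}. For the
$\ell$-torsion the trivial exponent is $\frac12$, which Ellenberg and
Venkatesh \cite{EV2} lowered to $\frac12-\frac1{2\ell(n-1)}$ under the
generalized Riemann hypothesis; see \cite{FSW} for applications of the recent
zero-free half-planes to class groups.

The input that we need is the case of Vojta's main conjecture
\cite[Conjecture~3.4.3]{vojta} in which the ground field is $\Q$ and the
boundary divisor is empty:
\begin{itemize}
\item[(V)] \emph{Let $X$ be a smooth projective variety over $\Q$ with
canonical divisor $K_X$, let $A$ be an ample divisor on $X$, and let
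$\eps>0$. Then there is a proper Zariski closed subset $Z\subset X$ such that
$$
h_{K_X}(x)\le\eps h_A(x)+O(1)\quad\text{for all }x\in X(\Q)\setminus Z.
$$}
\end{itemize}
A proof of Vojta's inequality, in greater generality than this, has been
announced by OpenAI \cite[Theorem~A]{OAI}, and the case of empty boundary is
applied in \cite{torus} to a conjecture of Bourgain. We know \cite{OAI} only
through \cite{torus} and have not checked its proof, so we display (V) as a
hypothesis. What is proved here is the implication; the conclusions are
unconditional provided that the announced result is correct. No other
unverified input is used.

Write $D_K$ for the absolute value of the discriminant of a number field $K$.
For a nontrivial permutation group $\Gamma\subseteq S_n$, let $\ind(\Gamma)$
be the minimum of $n-\#\{\text{orbits of }g\}$ over the nonidentity elements
$g\in\Gamma$.
\begin{theorem}\label{thm:main}
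Assume \textup{(V)}, and let $n\ge2$, $\ell\ge1$, $N\ge1$ be integers and
$\eps>0$. Then:
\begin{enumerate}
\item There are $O_{n,\eps}(N^\eps)$ number fields of degree $n$ that are
unramified at all primes not dividing $N$. In particular, there are
$O_{n,\eps}(D^\eps)$ fields $K$ of degree $n$ with $D_K=D$.
\item Every number field $K$ of degree $n$ satisfies
$\#\Cl_K[\ell]\ll_{n,\ell,\eps}D_K^\eps$.
\item Let $F$ be a number field and $\Gamma\subseteq S_n$ a transitive group.
The number of extensions of $F$ of degree $n$, with Galois group $\Gamma$ and
relative discriminant of norm at most $B$, is
$O_{F,n,\eps}(B^{1/\ind(\Gamma)+\eps})$. In particular, there are
$O_{n,\eps}(B^{1+\eps})$ fields $K$ of degree $n$ with $D_K\le B$.
\item There are $O_\eps(N^\eps)$ representations
$\Gal(\Qbar/\Q)\to\GL_2(\C)$ of tetrahedral, octahedral or icosahedral type
with conductor $N$ and given determinant. In particular, if
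$p\equiv3\pmod4$ is prime and $h(-p)$ is the class number of
$\Q(\sqrt{-p})$, then
$$
\dim S_1\Bigl(\Gamma_0(p),\Bigl(\frac{\cdot}{p}\Bigr)\Bigr)
=\frac{h(-p)-1}2+O_\eps(p^\eps).
$$
\item There are $O_\eps(N^\eps)$ elliptic curves over $\Q$ of conductor $N$.
\end{enumerate}
\end{theorem}
All objects are counted up to isomorphism, and the implied constants are
ineffective. The dimension problem in (4) goes back to Serre \cite{serre};
Duke \cite{duke1} and Michel--Venkatesh \cite{MV} obtained the exponents
$\frac{11}{12}+\eps$ and $\frac67+\eps$ for the error term. The bound in (5)
was proposed in \cite{BS}. Our contribution is (1). The deductions of
(2)--(5) from it are known, and are included for completeness.

If there were too many fields with the same ramification, then many of their
lattices of integers would nearly coincide. A large number of such fields
together define a rational point on a variety of large dimension, and (V)
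supplies a short tangent vector at that point. It acts on each integral basis
by a rational matrix of bounded denominator, which is too small to be
nonzero. Several earlier ideas enter here. The canonical height is read as
the covolume of a lattice of tangent vectors, as in Peyre \cite{peyre}.
Arithmetic derivatives were extracted from the geometry of numbers by Vojta
\cite[Ch.~6]{vojta} and Pasten \cite{pasten}. Vojta's conjecture was applied
on blow-ups by Silverman \cite{silverman}, and McKinnon \cite{mckinnon} used
it to count points by showing that they repel one another. The use of many
points at once to gain uniformity comes from Caporaso, Harris and Mazur
\cite{CHM}. See also \cite{ESZB}, where number fields are treated as rational
points on stacks.

\section{Preliminaries}\label{sec:prelim}
For every place $v$ of $\Q$ we fix an embedding of $\Qbar$ in $\Qbar_v$, and
write $\|\cdot\|_v$ for the largest $v$-adic absolute value of the entries of
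a vector or matrix. We identify $S_n$ with the group of permutation matrices,
and note that
\begin{equation}\label{eq:trace}
2\le n-\tr g\le n\quad\text{for }g\in S_n\setminus\{1\}.
\end{equation}

Let $K$ be a number field of degree $n$. We list its embeddings
$\sigma_1,\ldots,\sigma_n$ in $\Qbar$ with the real ones first and the others
in conjugate pairs. An integral basis $\omega_1,\ldots,\omega_n$ gives a
matrix $M=(\sigma_a(\omega_b))_{a,b}$, with $\det(M)^2=\pm D_K$. Every Galois
conjugate of $M$ lies in $S_nM$. In particular $\overline{M}=JM$, where
$J\in S_n$ is symmetric and depends only on the signature of $K$.

For $p\le n$ the exponent of $p$ in $D_K$ is bounded in terms of $n$, since
$\Q_p$ has finitely many extensions of each degree. A prime $p>n$ is at most
tamely ramified, and its exponent is less than $n$. Hence
\begin{equation}\label{eq:disc}
D_K\ll_nN^n\quad\text{if $K$ is unramified outside $N$}.
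\end{equation}
For $p>n$, the degrees of the factors of $K\otimes\Q_p^{\mathrm{nr}}$ form a
partition of $n$, which we call the \emph{type} of $K$ at $p$.

\begin{lemma}\label{lem:fields}\leavevmode
\begin{enumerate}
\item The integral basis can be chosen so that $M=Q\Lambda U$, where $U$ is
real, upper triangular and unipotent, $Q^{\mathsf T}JQ$ is diagonal, the
entries of $Q^{\pm1}$ and $U^{\pm1}$ are $O_n(1)$, and
$\Lambda=\diag(\lambda_1,\ldots,\lambda_n)$ with
$\lambda_a\in\{1,2,4,8,\ldots\}$ and
$$
\lambda_1\ll_n\lambda_2\ll_n\cdots\ll_n\lambda_n\ll_nD_K^{1/2}.
$$
\item Let $M$ and $M_0$ be matrices of two fields with the same type at a
prime $p>n$. Then $M_0^{-1}gM\in\GL_n(\Zbar_p)$ for some $g\in S_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gram matrix of the basis for the Hermitian product on $\C^n$ is the real
positive definite matrix $M^{\mathsf T}JM$. Write it as
$U^{\mathsf T}\diag(\mu_1^2,\ldots,\mu_n^2)U$ with $U$ upper unipotent and
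$\mu_a>0$. By Hermite's reduction theory we may assume that
$|U_{ab}|\le\frac12$ for $a<b$ and that $\mu_{a+1}\ge\frac{\sqrt3}2\mu_a$. We
have $\mu_1\ge1$, because $\omega_1$ is a nonzero algebraic integer, and
$\mu_1\cdots\mu_n=D_K^{1/2}$. Thus $1\ll_n\mu_a\ll_nD_K^{1/2}$. Let
$\lambda_a$ be the least element of $\{1,2,4,\ldots\}$ with
$\lambda_a\ge\mu_a$, and put $Q=MU^{-1}\Lambda^{-1}$. Then
$\overline{Q}{}^{\mathsf T}Q=Q^{\mathsf T}JQ=\diag(\mu_a^2/\lambda_a^2)$,
which gives (1).

The field $\Q_p^{\mathrm{nr}}$ has just one extension of each degree prime to
$p$, and the formation of rings of integers commutes with unramified base
change. Hence the two rings of integers in (2) become isomorphic over
$\Zbar_p$. In other words, the subrings $M\Zbar_p^n$ and $M_0\Zbar_p^n$ of
$\Qbar_p^n$ are isomorphic $\Zbar_p$-algebras. An isomorphism extends to an
automorphism of the $\Qbar_p$-algebra $\Qbar_p^n$, that is, to a permutation
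$g$ of the coordinates.
\end{proof}

Next we put (V) into the form in which it will be used. Let $V$ be an affine
open subset of an affine space over $\Q$, and let $h$ be the absolute
logarithmic Weil height on that space. Suppose that a finite group $G$ acts
freely on $V$ over $\Q$, so that $\pi:V\to W=V/G$ is finite and \'etale. If
$P\in V(\Qbar)$ and $\pi(P)\in W(\Q)$ then
$T_PV=T_{\pi(P)}W\otimes_\Q\Qbar$, and we call the elements of the
$\Q$-vector space $T_{\pi(P)}W$ the \emph{rational} tangent vectors at $P$.

Fix numbers $\delta_v\in(0,1]$, equal to $1$ for all but finitely many places
$v$. We say that a rational map $f:V\dashrightarrow\A^r$ is \emph{isolated at
$(P,v)$} if it is regular at $P$, satisfies $\|f(P)\|_v\le\delta_v^{-1}$, and
$$
\|f(gP)-f(P)\|_v\ge\delta_v
$$
for every $g\in G$ such that $f$ is regular at $gP$ and $f(gP)\ne f(P)$.

\begin{lemma}\label{lem:vector}
Assume \textup{(V)}. Let $b_1,\ldots,b_m$ be $G$-invariant regular functions
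on $V$, and $\cF$ a finite set of rational maps from $V$ to affine spaces,
all defined over $\Q$. Let $k>m$, and suppose that $P_\nu\in V(\Qbar)$ and
$H_\nu\ge2$ are sequences with the following properties:
\begin{itemize}
\item[(a)] $\pi(P_\nu)\in W(\Q)$ and $h(P_\nu)\ll\log H_\nu$;
\item[(b)] $b_j(P_\nu)\in\Z$ and $|b_j(P_\nu)|\le H_\nu$ for all $j$;
\item[(c)] no closed $\Q$-subvariety of $V$ of dimension less than $k$
contains $P_\nu$ for infinitely many $\nu$.
\end{itemize}
Then there is a constant $C$ such that, for infinitely many $\nu$, there is a
nonzero rational tangent vector $\xi$ at $P_\nu$ with $db_j(\xi)=0$ for all
$j$ and
$$
\|df(\xi)\|_v\le
\begin{cases}
1&\text{if }v\ne\infty,\\
CH_\nu^{(2m+1)/(k-m)}&\text{if }v=\infty,
\end{cases}
$$
whenever $f\in\cF$ is isolated at $(P_\nu,v)$.
\end{lemma}
\begin{proof}
Let $X$ be minimal among the closed subsets of $W$ that contain
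$x_\nu=\pi(P_\nu)$ for infinitely many $\nu$, and discard the other terms.
Then $X$ is irreducible, $e=\dim X$ is at least $k$, and each proper closed
subset of $X$ contains only finitely many terms. We may therefore replace $X$
by any dense open subset, and in particular assume that it is smooth. Then
$\pi^{-1}(X)$ is the disjoint union of its irreducible components over $\Q$.
Passing to a subsequence, we assume that all $P_\nu$ lie on one component
$Y$. The map $Y\to X$ is an \'etale Galois cover, whose group is the
stabilizer $G_Y$ of $Y$. Members of $\cF$ that are regular at no point of $Y$
may be ignored, and after shrinking $X$ the others are regular at every point
of $Y$. Adding zero coordinates, we give them a common target $\A^r$.

For $1\le s\le r|G|$, let $L_s(w)=w_1+sw_2+\cdots+s^{r-1}w_r$. To each of the
functions $u=L_s\circ f$ on $Y$, with $f\in\cF$, we attach the polynomial
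$$
\Phi_u(T)=\prod_{u'}(T-u')=\sum_jc_jT^j,
$$
where $u'$ runs over the distinct functions $u\circ g$ with $g\in G_Y$. The
$c_j$ are regular functions on $X$. Shrinking $X$ again, we arrange that
$u-u'$ vanishes nowhere on $Y$ when $u'\ne u$. By resolution of
singularities, $X$ is a dense open subset of a smooth projective variety
$\Xbar$ to which all the maps $(c_0:c_1:\cdots)$ and $(1:b_j)$ extend as
morphisms to projective spaces. Since $\Xbar$ is smooth and connected and has
a rational point, it is geometrically irreducible.

Choose a positive integer $q$ such that $\Xbar$ has a smooth projective model
over $\Z[1/q]$ to which these morphisms extend. We take $q$ divisible by
$(r|G|)!$ and by every prime $p$ with $\delta_p<1$. For $p\nmid q$, the model
defines a norm $|\cdot|_p$ on the tangent bundle of $\Xbar(\Q_p)$. For
$p\mid q$ we use the norm defined by any locally constant family of
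$\Z_p$-lattices in the tangent bundle, and for $v=\infty$ a Riemannian
metric. For the rest of the proof, $\ll_v$ denotes an inequality whose
constant is independent of $\nu$ and of the tangent vector, and equals $1$ if
$v\nmid q\infty$. If $(c_0:c_1:\cdots)$ is one of our morphisms,
$x\in X(\Q)$, and $i$ is an index for which $|c_i(x)|_v$ is maximal, then
\begin{equation}\label{eq:lipschitz}
|d(c_j/c_i)(\xi)|_v\ll_v|\xi|_v\quad\text{for all }\xi\in T_xX.
\end{equation}
This holds for $v\nmid q\infty$ because the morphism extends to the model,
and at the other places because $\Xbar(\Q_v)$ is compact.

The vectors $\xi\in T_xX$ with $|\xi|_p\le1$ for all primes $p$ form a
lattice $\mathcal L_x$ in the Euclidean space $T_xX\otimes\R$. Our norms
induce an adelic metric on the anticanonical bundle, and the height attached
to that metric is $-\log\covol(\mathcal L_x)$. Hence
$$
\log\covol(\mathcal L_x)=h_{K_{\Xbar}}(x)+O(1).
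$$
Let $A$ be ample on $\Xbar$. As $Y\to\Xbar$ is a morphism, (a) gives
$h_A(x_\nu)\le C_1\log H_\nu$ for some $C_1>0$. We apply (V) with
$\eps=1/C_1$ and discard the finitely many terms in the exceptional set.
Dropping the subscript $\nu$, we obtain
\begin{equation}\label{eq:covol}
\covol(\mathcal L_x)\ll H.
\end{equation}

By (b) and \eqref{eq:lipschitz}, there is a fixed positive integer $q_1$ such
that each linear form $q_1\,db_j$ takes integer values on $\mathcal L_x$ and
has Euclidean norm $O(H^2)$. For $R\ge1$, consider the symmetric convex set
$$
\bigl\{\xi\in T_xX\otimes\R:\ |\xi|_\infty\le R,\quad
|q_1\,db_j(\xi)|<1\text{ for }1\le j\le m\bigr\}.
$$
Choose a subspace of codimension $m$ on which all $db_j$ vanish. Our set
contains the sum of the ball of radius $R/2$ in this subspace and a ball of
radius $\gg H^{-2}$ in its orthogonal complement. Its volume is therefore
$\gg R^{e-m}H^{-2m}\ge R^{k-m}H^{-2m}$. By \eqref{eq:covol} and Minkowski's
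theorem, there is a nonzero $\xi\in\mathcal L_x$ with
\begin{equation}\label{eq:xi}
db_j(\xi)=0\text{ for all }j
\quad\text{and}\quad|\xi|_\infty\ll H^{(2m+1)/(k-m)}.
\end{equation}

Now let $f\in\cF$ be isolated at $(P,v)$. Any $r$ of the forms $L_s$ make up
a Vandermonde matrix that is invertible over $\Z[1/q]$, so
\begin{equation}\label{eq:vandermonde}
\|w\|_v\ll_v\max_{s\in I}|L_s(w)|_v\quad\text{whenever }\#I=r.
\end{equation}
Thus, for each $w$ we have $\|w\|_v\ll_v|L_s(w)|_v$ for all but at most $r-1$
values of $s$. We apply this to the nonzero differences $f(gP)-f(P)$ with
$g\in G_Y$. Since $r|G|-(r-1)(|G|-1)\ge r$, there are $r$ values of $s$ that
work for all of them. Let $s$ be one of these, and put $u=L_s\circ f$. If
$u'=u\circ g\ne u$ then $u'(P)\ne u(P)$, so $f(gP)\ne f(P)$. As $f$ is
isolated, we get $1\ll_v|u(P)-u'(P)|_v$ and $|u(P)|_v\ll_v1$. Hence
$\max\{1,|u'(P)|_v\}\ll_v|u(P)-u'(P)|_v$. If $c_i(x)$ is a coefficient of
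$\Phi_u$ of maximal absolute value, it follows that
$$
|c_i(x)|_v\ll_v\prod_{u'\ne u}\max\{1,|u'(P)|_v\}
\ll_v\prod_{u'\ne u}|u(P)-u'(P)|_v=|\Phi_u'(u)(P)|_v.
$$
Differentiating the identity $\sum_j(c_j/c_i)u^j=0$ on $Y$ gives
$$
\frac{\Phi_u'(u)}{c_i}\,du=-\sum_ju^j\,d(c_j/c_i).
$$
By \eqref{eq:lipschitz} we conclude that $|du(\xi)|_v\ll_v|\xi|_v$. This
holds for $r$ values of $s$, so \eqref{eq:vandermonde} yields
$\|df(\xi)\|_v\ll_v|\xi|_v$. The lemma now follows from \eqref{eq:xi}, after
multiplying $\xi$ by a fixed power of $q$ to absorb the constants at the
primes dividing $q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The first four steps below prove (1) by contradiction, and the last two
deduce the remaining assertions.

\subsection{A cluster of fields}\label{sec:cluster}
Suppose that (1) fails for some $n$ and some $\eps\in(0,1)$. By
\eqref{eq:disc} and Hermite's theorem, the number of fields is finite for
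each $N$. Hence there is a sequence $N\to\infty$ along which at least
$N^\eps$ nonisomorphic fields of degree $n$ are unramified outside $N$. We
work along this sequence, and all implied constants are independent of $N$.
Put
$$
\eta=\frac{\eps}{8n^2}\quad\text{and}\quad t=\lceil N^\eta\rceil,
$$
and for each field choose $M=Q\Lambda U$ as in Lemma~\ref{lem:fields}(1).

We sort the fields by the matrices $J$ and $\Lambda$, by their types at the
primes $p>n$ dividing $N$, and by the position of $(Q,U)$ in a grid of mesh
$1/(2t)$. If $\omega(N)$ is the number of prime factors of $N$, the number of
classes is
$$
\ll(\log N)^n\,2^{n\omega(N)}\,t^{3n^2}\ll N^{\eps/2}.
$$
Let $\Sigma_N$ be the set of matrices $M$ in a largest class. Nonisomorphic
fields have different matrices, so $\#\Sigma_N\to\infty$. The corresponding
fields have the same type at every prime $p>n$, since they are all unramified
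at $p\nmid N$. They share $J$ and $\Lambda$, and any two of them satisfy
\begin{equation}\label{eq:cluster}
\|Q-Q'\|_\infty\le\frac1t\quad\text{and}\quad\|U-U'\|_\infty\le\frac1t.
\end{equation}
Passing to a subsequence, we assume that $J$ does not depend on $N$.

\subsection{Construction of a tangent vector}
Put $m=n^3+n+1$ and $H=N^{n+1}$, and fix $k>m$ so large that
\begin{equation}\label{eq:k}
\frac{(n+1)(2m+1)}{k-m}\le\frac\eta2.
\end{equation}
Let $V=\mathbb{G}_m\times\mathbb{G}_m^n\times\GL_n^{k+1}$, with coordinates
$(t,\Lambda,M_0,\ldots,M_k)$. The group $G=S_n^{k+1}$ acts freely on $V$ by
multiplying the matrices $M_i$ on the left. Taking the values of $t$ and
$\Lambda$ from \S\ref{sec:cluster} and any $M_0,\ldots,M_k\in\Sigma_N$, we
get a point $P\in V(\Qbar)$. Its Galois conjugates lie in $GP$, so $\pi(P)$
is rational. Its coordinates are algebraic integers all of whose conjugates
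are $O(N^{n/2})$, so $h(P)\ll\log H$.

We choose the $M_i$ so that condition (c) of Lemma~\ref{lem:vector} holds.
Some matrix entry $z$ takes at least $(\#\Sigma_N)^{1/n^2}$ values on
$\Sigma_N$, and along a subsequence its position is independent of $N$.
Enumerate the nonzero polynomials in $k$ variables over $\Q$ as
$F_1,F_2,\ldots$. A nonzero polynomial cannot vanish on the $k$th power of a
set whose size exceeds its degree. We can therefore choose the $M_i$ so that
$$
(F_1\cdots F_j)\bigl(z(M_1),\ldots,z(M_k)\bigr)\ne0,
$$
where $j\to\infty$ with $N$. On a subvariety of dimension less than $k$, the
functions $z(M_1),\ldots,z(M_k)$ satisfy a nontrivial polynomial relation.
Hence such a subvariety contains only finitely many of our points.

For $b_1,\ldots,b_m$ we take $t,\lambda_1,\ldots,\lambda_n$ and the $n^3$
functions
$$
\gamma_{bc}^a=\sum_{s=1}^n(M_0^{-1})_{as}(M_0)_{sb}(M_0)_{sc}.
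$$
These are regular and $G$-invariant. At $P$, the $\gamma_{bc}^a$ are the
structure constants of the integral basis belonging to $M_0$; that is,
$\omega_b\omega_c=\sum_a\gamma_{bc}^a\omega_a$. They are therefore integers,
and they are $O(N^n)$ because $M_0^{-1}=O(1)$. So condition (b) holds for
large $N$.

For a variable matrix $M$, there is a unique upper unipotent matrix $U$ of
rational functions of $M$ such that $(MU^{-1})^{\mathsf T}J(MU^{-1})$ is
diagonal. It is defined over $\Q$, and is regular wherever the leading
principal minors of $M^{\mathsf T}JM$ are nonzero. Applying this to $M_i$, we
obtain rational maps $U_i$ and $Q_i=M_iU_i^{-1}\Lambda^{-1}$ on $V$. They are
regular at $P$, where their values are the matrices of
Lemma~\ref{lem:fields}(1). Let $\cF$ consist of the maps
$$
M_i,\qquad M_0^{-1}gM_i,\qquad
f_i=\bigl(Q_0,\,U_0,\,Q_i,\,U_i,\,t(Q_i-Q_0),\,t(U_i-U_0)\bigr),
$$
for $1\le i\le k$ and $g\in S_n$. We take $\delta_p=1$ for $p>n$, and at the
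other places we take $\delta_v$ small enough, in terms of $n$, for the
verifications below.

For infinitely many $N$, Lemma~\ref{lem:vector} now provides a nonzero
rational tangent vector $\xi$ at $P$. We write $\dot f$ for $df(\xi)$, so
that $\dot t=0$, $\dot\Lambda=0$ and $\dot\gamma_{bc}^a=0$. Differentiate the
identity
$$
(M_0)_{sb}(M_0)_{sc}=\sum_a\gamma_{bc}^a(M_0)_{sa}.
$$
This shows that for each $s$, the $\Q$-linear map
$\omega_b\mapsto(\dot M_0)_{sb}$ is a derivation from a number field to
$\Qbar$, regarded as a module via $\sigma_s$. Any such derivation is zero.
Thus
\begin{equation}\label{eq:base}
\dot t=0,\quad\dot\Lambda=0\quad\text{and}\quad\dot M_0=0.
\end{equation}
For $1\le i\le k$, put
$$
\theta_i=M_i^{-1}\dot M_i.
$$
The entries of $M_i^{-1}dM_i$ are $G$-invariant differential forms over $\Q$,
so they descend to $V/G$. Since $\xi$ is rational, $\theta_i$ has rational
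entries. We shall show that $\theta_i=0$ for large $N$.

\subsection{The finite places}\label{sec:finite}
Let $p>n$. By Lemma~\ref{lem:fields}(2) there is $g\in S_n$ such that
$T=M_0^{-1}gM_i$ lies in $\GL_n(\Zbar_p)$. Any other value of this map on the
orbit $GP$ has the form $T'=M_0^{-1}g'M_i$ with $g'\ne g$. We have
$$
\tr\bigl(T^{-1}(T-T')\bigr)=n-\tr(g^{-1}g'),
$$
which is a $p$-adic unit by \eqref{eq:trace}. Hence $\|T-T'\|_p\ge1$. The map
$M_0^{-1}gM_i$ is therefore isolated at $(P,p)$, and $\|\dot T\|_p\le1$. By
\eqref{eq:base} we have $\theta_i=T^{-1}\dot T$, so $\theta_i$ is
$p$-integral.

Now let $p\le n$. Then $\|M_i\|_p\le1$, and $\|M_i^{-1}\|_p\ll_n1$ because
the exponent of $p$ in the discriminant is bounded. For $g\ne1$, the matrix
$g-1=(gM_i-M_i)M_i^{-1}$ has an entry equal to $1$, so
$\|gM_i-M_i\|_p\gg_n1$. Thus $M_i$ is isolated at $(P,p)$. It follows that
$\|\dot M_i\|_p\le1$ and $\|\theta_i\|_p\ll_n1$.

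Together, these estimates show that the denominators of the entries of
$\theta_i$ are bounded independently of $N$.

\subsection{The archimedean place}
We first check that $f_i$ is isolated at $(P,\infty)$. By
Lemma~\ref{lem:fields}(1) and \eqref{eq:cluster}, we have
$\|f_i(P)\|_\infty\ll_n1$. Suppose that $f_i$ is regular at
$P'=(g_0,\ldots,g_k)P$ and that $f_i(P')\ne f_i(P)$. Then $g_j\ne1$ for some
$j\in\{0,i\}$. Write $Q,U$ for the values of $Q_j,U_j$ at $P$, and $Q',U'$
for their values at $P'$. From $Q'\Lambda U'=g_jQ\Lambda U$ we see that
$$
Q^{-1}g_j^{-1}Q'=\Lambda U(U')^{-1}\Lambda^{-1}
$$
is unipotent. By \eqref{eq:trace},
$$
\tr\bigl(Q^{-1}g_j^{-1}(Q'-Q)\bigr)=n-\tr g_j^{-1}\ge2.
$$
Since $Q^{-1}=O_n(1)$, this gives $\|Q'-Q\|_\infty\gg_n1$, as required.

By \eqref{eq:base}, the last two components of $\dot f_i$ are $t\dot Q_i$ and
$t\dot U_i$. Lemma~\ref{lem:vector} and \eqref{eq:k} show that they are
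$O(N^{\eta/2})$. From now on we omit the subscript $i$, and put
$E=Q^{-1}\dot Q$. Since $t\ge N^\eta$, we have
\begin{equation}\label{eq:small}
E=O(N^{-\eta/2})\quad\text{and}\quad\dot U=O(N^{-\eta/2}).
\end{equation}
Differentiating $M=Q\Lambda U$ gives
\begin{equation}\label{eq:theta}
\theta=U^{-1}(\Lambda^{-1}E\Lambda)U+U^{-1}\dot U.
\end{equation}
The $(a,b)$ entry of $\Lambda^{-1}E\Lambda$ is $E_{ab}\lambda_b/\lambda_a$,
which is $O(N^{-\eta/2})$ when $a\ge b$. The matrices $U^{\pm1}$ are bounded
and upper triangular, and $\dot U$ is strictly upper triangular. Hence
$\theta$ differs from a strictly upper triangular matrix by
$O(N^{-\eta/2})$. Its entries are rational numbers of bounded denominator, by
\S\ref{sec:finite}, so for large $N$ it is strictly upper triangular. By
\eqref{eq:theta}, the same is then true of $E$.

The matrix of rational functions $\Delta=Q^{\mathsf T}JQ$ is diagonal, and so
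$$
\dot\Delta=E^{\mathsf T}\Delta+\Delta E
$$
is diagonal. The first term on the right is strictly lower triangular and the
second is strictly upper triangular, so both vanish. As $\Delta$ is
invertible at $P$, we get $E=0$. Now \eqref{eq:small} and \eqref{eq:theta}
give $\theta=O(N^{-\eta/2})$, and a second appeal to \S\ref{sec:finite} shows
that $\theta=0$ for large $N$.

Thus $\dot M_i=0$ for $1\le i\le k$. With \eqref{eq:base}, this means that
$\xi=0$. That is a contradiction, and (1) is proved.

\subsection{Class groups and Malle's bound}
An isomorphism class of number fields of degree $d$ is represented by at most
$d$ subfields of $\Qbar$, so (1) also holds if we count subfields of $\Qbar$.

Let $K$ have degree $n$. The order of $\Cl_K[\ell]$ is the number of
characters of $\Cl_K$ of order dividing $\ell$. By class field theory, each
such character cuts out an unramified cyclic extension of $K$ of degree at
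most $\ell$, and each extension arises from at most $\ell$ characters. These
extensions have degree at most $n\ell$ over $\Q$ and are unramified outside
$D_K$. Hence (1) implies (2).

Let $L/F$ be an extension as in (3), and let $d\le B$ be the norm of its
relative discriminant. A prime of $F$ above $p>n$ is at most tamely ramified
in $L$. Its exponent in the discriminant is $n-\#\{\text{orbits of }g\}$,
where $g\in\Gamma$ generates the inertia group. Thus every prime $p>n$
dividing $d$ occurs with exponent at least $\ind(\Gamma)$. There are
$O_{n,\eps}(B^{1/\ind(\Gamma)+\eps})$ such integers $d\le B$. For each of
them, $L$ has degree $n[F:\Q]$ and is unramified outside $dD_F$, so (1)
leaves $O_{F,n,\eps}(B^\eps)$ possibilities. This gives (3).

\subsection{Forms of weight one and elliptic curves}
For a representation as in (4), the kernel of the associated projective
representation cuts out a field of degree $12$, $24$ or $60$ that is
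unramified outside $N$. There are $O_\eps(N^\eps)$ such fields. Each of
$A_4$, $S_4$ and $A_5$ has finitely many embeddings in $\PGL_2(\C)$ up to
conjugacy. Two of our representations with the same projectivization and the
same determinant differ by a character of order at most $2$ that is
unramified outside $N$, and there are at most $2^{\omega(N)+1}$ of those.
This proves the first assertion of (4). The space of cusp forms in the second
assertion has a basis of newforms, which by \cite{DS} give distinct
irreducible representations of conductor $p$ with the same determinant.
Exactly $(h(-p)-1)/2$ of them are dihedral \cite[\S\S8--9]{serre}, so the
formula follows.

Finally, let $\mathcal E$ be an elliptic curve over $\Q$ of conductor $N$.
The field $L=\Q(\mathcal E[2])$ has degree at most $6$ and is unramified
outside $2N$, so there are $O_\eps(N^\eps)$ choices for it. Let $S$ be the
set of places of $L$ dividing $2N\infty$, and let $\lambda\in L$ be a
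Legendre parameter of $\mathcal E$. Since
$$
j(\mathcal E)=256\,\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}
$$
is an $S$-integer, both $\lambda$ and $1-\lambda$ are $S$-units. By Evertse's
theorem \cite{evertse}, the equation $x+y=1$ has at most
$3\cdot7^{[L:\Q]+2\#S}$ solutions in $S$-units of $L$. As
$\#S\le6(\omega(N)+2)$, this number is $O_\eps(N^\eps)$. Curves with the same
$j$-invariant are twists of one another by classes
$d\in\Q^\times/(\Q^\times)^w$, where $w\in\{2,4,6\}$ depends only on $j$.
Twisting multiplies the discriminant by $d^{12/w}$, up to twelfth powers. So
if both curves have good reduction outside $N$, the exponent in $d$ of every
prime $p\nmid6N$ is divisible by $w$. This leaves at most
$2\cdot6^{\omega(6N)}$ twists. Multiplying the three bounds gives (5), and
the theorem is proved.

\begin{thebibliography}{99}
\bibitem{torus}
\emph{Bourgain's conjecture for the two-torus via Vojta's height inequality},
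preprint (2026), arXiv:2612.21341.

\bibitem{BS}
A.~Brumer and J.~H. Silverman, \emph{The number of elliptic curves over $\Q$
with conductor $N$}, Manuscripta Math. \textbf{91} (1996), 95--102.

\bibitem{CHM}
L.~Caporaso, J.~Harris, and B.~Mazur, \emph{Uniformity of rational points},
J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem{CK}
S.~Chan and P.~Koymans, \emph{A new pointwise bound for $3$-torsion of class
groups}, preprint (2025).

\bibitem{DS}
P.~Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{7} (1974), 507--530.

\bibitem{duke1}
W.~Duke, \emph{The dimension of the space of cusp forms of weight one},
Internat. Math. Res. Notices (1995), 99--109.

\bibitem{duke2}
W.~Duke, \emph{Bounds for arithmetic multiplicities}, Proceedings of the
International Congress of Mathematicians, Vol.~II (Berlin, 1998), 163--172.

\bibitem{ESZB}
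J.~S. Ellenberg, M.~Satriano, and D.~Zureick-Brown, \emph{Heights on stacks
and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma
\textbf{11} (2023), e14.

\bibitem{EV1}
J.~S. Ellenberg and A.~Venkatesh, \emph{Counting extensions of function
fields with bounded discriminant and specified Galois group}, Geometric
methods in algebra and number theory, Progr. Math., vol. 235, Birkh\"auser,
2005, 151--168.

\bibitem{EV2}
J.~S. Ellenberg and A.~Venkatesh, \emph{Reflection principles and bounds for
class group torsion}, Int. Math. Res. Not. (2007), Art. ID rnm002.

\bibitem{evertse}
J.-H. Evertse, \emph{On equations in $S$-units and the Thue--Mahler
equation}, Invent. Math. \textbf{75} (1984), 561--584.

\bibitem{FSW}
C.~Frei, E.~Sofos, and M.~Widmer, \emph{Some applications of the
quasi-Riemann hypothesis to class groups and small generators of number
fields}, preprint (2026), arXiv:2610.18491.

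\bibitem{KW}
J.~Kl\"uners and J.~Wang, \emph{$\ell$-torsion bounds for the class group of
number fields with an $\ell$-group as Galois group}, Proc. Amer. Math. Soc.
\textbf{150} (2022), 2793--2805.

\bibitem{LOT}
R.~J. Lemke Oliver and F.~Thorne, \emph{Upper bounds on number fields of
given degree and bounded discriminant}, Duke Math. J. \textbf{171} (2022),
3077--3087.

\bibitem{malle}
G.~Malle, \emph{On the distribution of Galois groups}, J. Number Theory
\textbf{92} (2002), 315--329.

\bibitem{mckinnon}
D.~McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture
for $K3$ surfaces}, Bull. Lond. Math. Soc. \textbf{43} (2011), 1111--1118.

\bibitem{MV}
P.~Michel and A.~Venkatesh, \emph{On the dimension of the space of cusp forms
associated to $2$-dimensional complex Galois representations}, Int. Math.
Res. Not. (2002), 2021--2027.

\bibitem{OAI}
OpenAI, manuscript on Vojta's height inequality (2026), cited as [OAI26] in
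\cite{torus}.

\bibitem{pasten}
H.~Pasten, \emph{Arithmetic derivatives through geometry of numbers}, Canad.
Math. Bull. \textbf{65} (2022), 906--923.

\bibitem{peyre}
E.~Peyre, \emph{Libert\'e et accumulation}, Doc. Math. \textbf{22} (2017),
1615--1659.

\bibitem{PTW}
L.~B. Pierce, C.~L. Turnage-Butterbaugh, and M.~M. Wood, \emph{On a
conjecture for $\ell$-torsion in class groups of number fields: from the
perspective of moments}, Math. Res. Lett. \textbf{28} (2021), 575--621.

\bibitem{serre}
J.-P. Serre, \emph{Modular forms of weight one and Galois representations},
Algebraic number fields (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem{silverman}
J.~H. Silverman, \emph{Generalized greatest common divisors, divisibility
sequences, and Vojta's conjecture for blowups}, Monatsh. Math. \textbf{145}
(2005), 333--350.

\bibitem{vojta}
P.~Vojta, \emph{Diophantine approximations and value distribution theory},
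Lecture Notes in Math., vol. 1239, Springer, 1987.

\bibitem{zhang}
S.-W. Zhang, \emph{Equidistribution of CM-points on quaternion Shimura
varieties}, Int. Math. Res. Not. (2005), 3657--3689.
\end{thebibliography}
\end{document}
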